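\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\id}{\mathrm{id}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\artanh}{\operatorname{artanh}}

\title{Splitting and Chaos in Almost Every Small Vortex Bubble}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A volume preserving map of $\R^3$ can create a vortex bubble of size $\eps$ when a fixed point with multipliers $1,e^{\pm i\omega}$ bifurcates into two saddle-foci. For typical $\omega$ the two dimensional manifolds forming the wall of the bubble agree to all orders in $\eps$. We prove that they are nevertheless split, by $\exp(-\eps^{-1/2+o(1)})$. We deduce that the primary heteroclinic set meets the equator of the bubble $\eps^{-1/2+o(1)}$ times, and that the topological entropy is at least $\eps^{3/2+o(1)}$. These results hold for almost every $\omega$ and all small $\eps$ outside a set whose measure vanishes to infinite order at zero. They apply to the quadratic Lomel\'{\i} map for almost every choice of its quadratic coefficients, and to any analytic family which forms a bubble after composition with almost any quadratic shear. The lower bound is obtained at resonances of high order and then propagated through parameter space by analytic continuation.
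\end{abstract}

\section{Introduction}

Stable and unstable manifolds organize the global behavior of a nonlinear map, and the first question about two of them is whether they coincide or cross. A transverse homoclinic crossing produces a horseshoe \cite{Smale}. In three dimensions there is another basic possibility: the two dimensional unstable manifold of a fixed point $p_1$ may cross the two dimensional stable manifold of a second fixed point $p_2$ along curves. These curves lead from $p_1$ to $p_2$ and not back, so Smale's theorem does not apply to them.

For volume preserving maps the main instance is the \emph{vortex bubble}, in which the two manifolds enclose a region and their splitting controls transport in and out of it. The standard model is the quadratic Lomel\'{\i} map \cite{LM,DM}. Capi\'nski and Mireles James \cite{CMJ} gave computer assisted proofs of the existence of heteroclinic loops and arcs for two members of this family. Three questions then arise for the family as a whole. How large is the splitting? How complicated is the heteroclinic set? Is the dynamics chaotic?

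We answer these questions near the bifurcation at which the bubble is born. There a fixed point with multipliers $1,e^{\pm i\omega}$ splits into two saddle-foci at a distance of order $\eps$. Let $S$ be the size of the splitting, $\mathcal N$ the number of primary heteroclinic points on the equator of the bubble, and $h_{\rm top}$ the topological entropy. For typical parameters we prove that
\begin{equation}\label{eq:intro}
S=\exp\bigl(-\eps^{-1/2+o(1)}\bigr),\qquad
\mathcal N=\eps^{-1/2+o(1)},\qquad
h_{\rm top}\ge \eps^{3/2+o(1)}.
\end{equation}
The factors $\eps^{o(1)}$ are bounded by powers of $\log(1/\eps)$. In particular the entropy is polynomially large, although the splitting which causes it is exponentially small.

The difficulty is that the normal form is integrable to all orders when $\omega/2\pi$ is irrational \cite{DM}. For flows, the corresponding bifurcation is the Hopf-zero singularity. Broer and Vegter \cite{BV} produced chaos there by flat perturbations. In the analytic case Baldom\'a, Castej\'on and Seara \cite{BCS} computed the splitting, and Baldom\'a, Ib\'a\~nez and Seara \cite{BIS} found Shilnikov orbits at a sequence of parameter values, provided certain Stokes constants are nonzero. A map has two fast frequencies, $\omega$ and $2\pi$, and the dominant harmonic of the splitting changes as $\eps\to0$. Upper bounds for such quasi-periodic problems go back to Sim\'o \cite{Simo}. Lower bounds were proved in \cite{DGJS,DGG} for Hamiltonian models in which an additional small parameter makes the Melnikov method valid. For volume preserving maps, Lomel\'{\i} and Ram\'{\i}rez-Ros \cite{LRR} treated perturbations of an integrable bubble of fixed size. The bubble at its birth was explored in \cite{DM,MMSV}. Murillo and Vieiro \cite{MV} recently described the changes of dominant harmonic in concrete families by locating the iterate closest to the identity. We know of no earlier proof of a lower bound as in \eqref{eq:intro}, or of positive entropy for typical parameters near this bifurcation.

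The proof has two main parts. The first is the lower bound on $S$. At a resonance $\omega=2\pi p/q$ the splitting has order $\eps^{q-3}$, and its leading coefficient is an obstruction in the parameterization method \cite{CFL}. We show that a lower bound on this coefficient forces the splitting to be at least $q^{-Cq}$ at some $\eps$ close to $q^{-2}$. A typical parameter lies near such a point, and the splitting is holomorphic in the parameters, so the bound propagates. The second part is geometric. The splitting is much larger than the error with which the axis of the bubble is invariant. Hence we can follow an arc around the bubble and show that it returns stretched across many lobes.

Several tools are borrowed. Averaging near periodic frequencies is Lochak's method \cite{Lochak}, and its use for the present splitting problem appears in \cite{MV}. We use Neishtadt's theorem \cite{Nei} in the form given by Gelfreich and Vieiro \cite{GV}. Our upper bound on $S$ is a variant of these known arguments. Passing from one special parameter to almost all by polynomial dependence is in the spirit of P\'erez-Marco \cite{PM}. The geometry of the return map is that of a Bykov cycle \cite{Bykov}.

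Section \ref{sec:prelim} fixes notation and states the theorems. Section \ref{sec:manifolds} constructs the splitting function, and Section \ref{sec:size} estimates it. Section \ref{sec:chaos} treats the heteroclinic set and the entropy. Section \ref{sec:lomeli} verifies our hypothesis for the Lomel\'{\i} map and for almost every analytic family. One technical lemma is proved in the appendix.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations}

We put $\ell=\log(1/\eps)$. For positive quantities, $x\lesssim y$ means that $x\le \ell^Cy$ for some constant $C$ and all small $\eps$, and $x\approx y$ means $x\lesssim y\lesssim x$. The letters $C$ and $c$ denote large and small positive constants, except that $c$ is also a coefficient of the Lomel\'{\i} map. We write $\exp Y$ for the time one map of a vector field $Y$.

Let $\mathcal D_\gamma$ be the set of $\omega$ such that
$\operatorname{dist}(q\omega,2\pi\mathbb Z)\ge\gamma/(q\log^2(q+1))$ for all $q\ge1$.
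The union of these sets over $\gamma>0$ has full measure. For $\omega\in\mathcal D_\gamma$, continued fractions give two facts.
\begin{itemize}
\item[(D1)] For $x\ge2$ there is a reduced fraction $p/q$ with $x\le q\le Cx\log^2x$ and $|\omega-2\pi p/q|\le2\pi/q^2$.
\item[(D2)] Any $n\ge2$ consecutive multiples of $\omega$ are $c/(n\log^2n)$-separated and $C(\log^2n)/n$-dense modulo $2\pi$.
\end{itemize}

We use the following standard form of the Cartan--Remez inequality \cite{Brudnyi,NSV}.

\begin{lemma}\label{lem:remez}
Let $U\subset\C^n$ be a domain, $K\subset U$ a compact set, and $B\subset U\cap\R^n$ a closed cube. There is $C$ with the following property. If $h$ is holomorphic on $U$, $|h|\le1$, and $\max_K|h|\ge e^{-A}$ with $A\ge1$, then
\[
\Leb\{x\in B:|h(x)|<t^{CA}\}\le t\,\Leb B\qquad(0<t\le1/2).
\]
\end{lemma}

Indeed, the two constants theorem gives a point of $B$ where $|h|\ge e^{-CA}$, and Cartan's lemma applies on each real line through that point. We also use the Earle--Hamilton theorem \cite{EH}: if a holomorphic self-map of a bounded domain in a Banach space has image at positive distance from the boundary, then it has a unique fixed point, which attracts every orbit.

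\subsection{Vortex bubbles and the Lomel\'{\i} map}\label{sec:bubbles}

Let $I\subset(0,\pi)$ be an open interval. We consider maps $f_{\mu,\omega}$ of a neighborhood of $0\in\R^3$, with Jacobian $1$, which are real analytic jointly in the point, in $\mu$ near $0$, and in $\omega\in I$. We assume that $f_{0,\omega}$ fixes the origin, with multipliers $\lambda=e^{i\omega}$, $\bar\lambda$ and $1$. Choose corresponding eigenvectors $e,\bar e,e_0$ depending analytically on $\omega$, and write points as $\zeta e+\bar\zeta\bar e+we_0$. Let $k_0,k_1,k_2$ be the coefficients of $\mu$, $w^2$, $\zeta\bar\zeta$ in the $w$ component of the map.

\begin{definition}
The family is a \emph{bubble family} if $k_0k_1<0<k_1k_2$ on $I$. For $\mu>0$ we then put $\eps=\sqrt{|k_0k_1|\mu}$.
\end{definition}

The main example is the Lomel\'{\i} map
\[
(x,y,z)\mapsto(z+\alpha+\tau x+Q(x,y),\,x,\,y),\qquad Q(x,y)=ax^2+bxy+cy^2,\quad a+b+c=1.
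\]
Put $d=a-c$, and suppose $d\ne1$. Translating each coordinate by $\tau/2$ gives
\begin{equation}\label{eq:lomeli}
f(x,y,z)=(z+T(x-y)-\mu+Q(x,y),\,x,\,y),\qquad \mu=\frac{\tau^2}4-\alpha,\quad T=\frac{\tau(1-d)}2.
\end{equation}
We set $T=1+2\cos\omega$ and use $(\mu,\omega)$ as parameters in place of $(\alpha,\tau)$. With $e=(\lambda,1,\bar\lambda)$ and $e_0=(1,1,1)$ one finds
\[
k_1=-k_0=\frac1{2-2\cos\omega},\qquad k_2=2k_1(a+c+b\cos\omega).
\]
Thus \eqref{eq:lomeli} is a bubble family on the interval where $a+c+b\cos\omega>0$. This is all of $(0,\pi)$ if $Q$ is positive definite.

\subsection{The scaled map}\label{sec:scaled}

We complexify by treating $\eta=\bar\zeta$ as an independent variable, and write $X=(\zeta,\eta,w)$. Let $R_\vartheta X=(e^{i\vartheta}\zeta,e^{-i\vartheta}\eta,w)$. An object commuting with all $R_\vartheta$ is called \emph{symmetric}. A vector field $W$ has \emph{weight} $k$ if $R_{-\vartheta}\circ W\circ R_\vartheta=e^{ik\vartheta}W$. A monomial field of degree $n$ has weight at most $n+1$ in modulus.

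In a bubble family, replace $w$ by $\eps w/k_1$ and $\zeta$ by $\eps\zeta\sqrt{2/(k_1k_2)}$. The map becomes $R_\omega\circ(\id+\sum_{j\ge1}\eps^jG_j)$, where $G_j$ is a polynomial of degree at most $j+1$. The terms of degree exactly $j+1$ come from the Taylor series of $f_{0,\omega}$. As a formal series in $\eps$ the map therefore equals $R_\omega\circ\exp Y$, where $Y$ belongs to the Lie algebra
\[
\mathfrak g=\Bigl\{\sum_{j\ge1}\eps^jY_j:\ Y_j\text{ real, polynomial and divergence free, }\deg Y_j\le j+1\Bigr\}.
\]
Conjugation by $\exp(\eps^jW)$, for a suitable $\eps^jW\in\mathfrak g$, removes from $Y_j$ every weight $k$ with $e^{ik\omega}\ne1$, and does not change lower orders. The symmetric part of $Y_1$ is the field
\begin{equation}\label{eq:V0}
V_0:\qquad \dot\zeta=-(1+i\beta)w\zeta,\qquad\dot\eta=-(1-i\beta)w\eta,\qquad\dot w=w^2-1+2\zeta\eta,
\end{equation}
with $\beta=\beta(\omega)$ real. Here the last equation is our normalization, and the real part of the coefficient $1+i\beta$ is forced by zero divergence. Put
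\[
g=1-w^2-\zeta\eta .
\]
Then $V_0g=2wg$, and $H=\zeta\eta g$ is a first integral. The sphere $g=0$ is filled by orbits from the south pole to the north pole, and the axis $\zeta=\eta=0$ carries a connection in the other direction.

Fix a compact interval $J\subset I\setminus\{\pi/2,2\pi/3\}$. Two normalization steps give a volume preserving map
\begin{equation}\label{eq:F}
F=F_{\eps,\omega}=R_\omega\circ\exp(\eps V_0+\eps^2V_1)+O(\eps^3),\qquad V_1\text{ symmetric}.
\end{equation}
It is holomorphic for $X$ in the polydisc $\mathbb B_4$ of radius $4$, for small complex $\eps$, and for $\omega$ in a complex neighborhood of $J$. From now on we work with $F$.

Near the band $g=0$, $|w|\le1/2$ we use coordinates $(\theta,w,g)$, where $\zeta=e^{i\theta}\sqrt{1-w^2-g}$ and $\eta=e^{-i\theta}\sqrt{1-w^2-g}$. We will see in Section \ref{sec:manifolds} that $F$ has fixed points $p_1$ and $p_2$ near the south and north poles. The local manifolds $W^u(p_1)$ and $W^s(p_2)$ extend over the band as graphs $g=\gamma^u(\theta,w)$ and $g=\gamma^s(\theta,w)$. We define
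\[
\Delta=\gamma^u-\gamma^s,\qquad S=\max_{\theta\in\R,\ |w|\le1/2}|\Delta(\theta,w)|.
\]
The zeros of $\Delta$ are the \emph{primary heteroclinic points} in the band. We let $\mathcal N$ be the number of them on the \emph{equator} $w=0$.

\subsection{Statement of results}

Let $\omega=2\pi p/q\in I$, with $p/q$ reduced and $q\ge5$. Consider the invariance equation
\begin{equation}\label{eq:param}
f_{0,\omega}(K(\zeta))=K(\lambda\zeta),\qquad K(\zeta)=\zeta e+\sum_{j\ge2}K_j\zeta^j .
\end{equation}
The homological equations determine $K_2,\dots,K_{q-2}$. The next one is singular, because $\lambda^{q-1}=\bar\lambda$.

\begin{definition}
The \emph{resonant coefficient} $\Theta_{p/q}$ is the $\bar e$ component of the coefficient of $\zeta^{q-1}$ in $f_{0,\omega}(K(\zeta))-K(\lambda\zeta)$. It does not depend on $K_j$ for $j\ge q-1$. The family is \emph{nondegenerate} if for every compact $J\subset I$ there is $M$ such that
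$|\Theta_{p/q}|\ge q^{-Mq}$ for all but finitely many $2\pi p/q\in J$.
\end{definition}

\begin{theorem}\label{thm:main}
Consider a nondegenerate bubble family. For almost every $\omega\in I$ there is a set $\mathcal E\subset(0,\infty)$, with $\Leb(\mathcal E\cap(0,r))=O(r^n)$ as $r\to0$ for every $n$, such that the following hold for all sufficiently small $\eps\notin\mathcal E$.
\begin{enumerate}
\item[(i)] $\log(1/S)\approx\eps^{-1/2}$.
\item[(ii)] $\mathcal N\approx\eps^{-1/2}$.
\item[(iii)] The map $f_{\mu,\omega}$ has a compact invariant set, within distance $O(\eps)$ of the origin, on which $h_{\rm top}\gtrsim\eps^{3/2}$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:nondeg}
\begin{enumerate}
\item[(a)] Fix $a-c\ne1$. For almost every value of $a+c$, the Lomel\'{\i} family \eqref{eq:lomeli} is nondegenerate.
\item[(b)] Let $f_{\mu,\omega}$ be any analytic family as in Section \ref{sec:bubbles}, written in linear coordinates in which $Df_{0,\omega}(0)$ is the linear part of \eqref{eq:lomeli}. For almost every real quadratic form $Q$, its composition $\Sigma_Q\circ f_{\mu,\omega}$ with the shear $\Sigma_Q(x,y,z)=(x+Q(y,z),y,z)$ is nondegenerate.
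\end{enumerate}
In both cases Theorem \ref{thm:main} applies on every interval on which the family is a bubble family.
\end{theorem}

\begin{remark}
Part (a) includes the reversible subfamily $a=c$. The theorems concern typical parameters and do not certify a prescribed one. We do not know whether $\mathcal E$ can be removed, or whether the exponent $3/2$ is optimal.
\end{remark}

\section{The local stable/unstable manifolds}\label{sec:manifolds}

We need the manifolds for all maps of the form
\begin{equation}\label{eq:class}
\Phi=R_\vartheta\circ(\id+hV),\qquad\vartheta\in\R,\quad h>0,
\end{equation}
where $V$ is holomorphic on $\mathbb B_2$, not necessarily real, and close to $V_0$ in the supremum norm. Constants in this section are uniform in $\vartheta$, in $h$, and in $\beta$ from a bounded set.

Near the sphere, away from the south pole, introduce
\[
u_1=\zeta(1+w)^{-1-i\beta},\qquad u_2=\eta(1+w)^{-1+i\beta},\qquad y=(1+w)^2g .
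\]
On the sphere $u_1u_2=(1-w)/(1+w)$. Let $D=\{|u_1|<3,\ |u_2|<3,\ |u_2-\bar u_1|<\rho_0\}$. For small $\rho_0$ and $r_0$, these are holomorphic coordinates near $\overline D\times\{|y|\le r_0\}$. Since $\dot w=1-w^2-2g$, the field $V_0$ reads
\[
\dot u_1=-(1+i\beta)u_1+O(y),\qquad\dot u_2=-(1-i\beta)u_2+O(y),\qquad\dot y=2y+O(y^2).
\]

\begin{lemma}\label{lem:graph}
One can choose $\rho_0,r_0,\delta>0$ so that the following holds for $h\le\delta$ and $\|V-V_0\|<2\delta$. There is a unique holomorphic function $\psi$ on $D$ with $\|\psi\|<r_0$ whose graph $y=\psi(u)$ is mapped into itself by $\Phi$. All orbits on the graph converge to a fixed point $p_2$. The function $\psi$ depends holomorphically on $V$, and $\|\psi\|\le C(\|V-V_0\|+h)$.
\end{lemma}

\begin{proof}
Put $\kappa=\|V-V_0\|+h$ and $m=e^{i\vartheta}(1-h(1+i\beta))$. The map is
\[
u'=(mu_1,\bar mu_2)+hO(|y|+\kappa),\qquad y'=(1+2h)y+hO(|y|^2+\kappa).
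\]
The point $(mu_1,\bar mu_2)$ lies in $|m|D$, which is at distance at least $c\rho_0h$ from the complement of $D$. Choose $\delta\ll r_0\ll\rho_0$. Then for $u\in D$ and $|y|\le r_0$, the point $u'$ lies in a fixed compact subset of $D$ (depending on $h$), and $|y'-(1+2h)y|\le hr_0/2$.

Let $\|\psi\|<r_0$. By Rouch\'e's theorem, the equation $y'(u,y)=\psi(u'(u,y))$ has exactly one root with $|y|<r_0$. This root satisfies $(1+2h)|y|\le(1+h/2)r_0$, so $|y|\le(1-h)r_0$. The graph transform is therefore a holomorphic map of a ball in $H^\infty(D)$ strictly into itself. Let $\psi$ be its Earle--Hamilton fixed point. It is a bounded limit of functions holomorphic in $V$, and so is holomorphic in $V$.

Invariance gives $(1+2h)\|\psi\|\le\|\psi\|+Ch(\|\psi\|^2+\kappa)$, whence $\|\psi\|\le C\kappa$. Finally, the Earle--Hamilton theorem applied to $u\mapsto u'(u,\psi(u))$ gives the convergence of orbits.
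\end{proof}

The reflection $w\mapsto-w$ takes $V_0$ to $-V_0$. After this reflection $\Phi^{-1}$ again has the form \eqref{eq:class}, on a slightly smaller polydisc. So, decreasing $\delta$, we also obtain a backward invariant graph through a fixed point $p_1$ near the south pole. Solving for $g$ gives functions $\gamma^s$, $\gamma^u$ and $\Delta=\gamma^u-\gamma^s$. They are holomorphic on a fixed complex neighborhood of the band $\theta\in\R$, $|w|\le1/2$, they depend holomorphically on $V$, and $|\Delta|\le1$. We record three consequences.

\begin{itemize}
\item[(P1)] By Cauchy's estimate, $\psi$ and $\Delta$ are Lipschitz functions of $V$ on $\|V-V_0\|\le\delta$, uniformly in $h$ and $\vartheta$.
\item[(P2)] By uniqueness, the graphs are invariant under every rotation commuting with $\Phi$. They are also the graphs of any iterate of $\Phi$ to which the lemma applies. If $Y$ is a field close to $V_0$, the maps $\exp(2^{-j}Y)$ thus share their graphs for large $j$. In the limit these graphs are invariant under the flow, so they are the graphs of $\exp(hY)$ for every small $h>0$. We denote their splitting function by $\Delta[Y]$. It is holomorphic in $Y$.
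\item[(P3)] For real $V$ the graphs are real, and are pieces of $W^u(p_1)$ and $W^s(p_2)$. Hence $\Delta$ does not depend on small changes of the $\beta$ used in the coordinates. A conjugacy of the form $\id+O(\eps)$ replaces $\Delta$ by $(1+O(\eps))\,\Delta\circ(\id+O(\eps))$.
\end{itemize}

\section{Size of the splitting}\label{sec:size}

\subsection{Resonant frequencies}

In this subsection $\omega_q=2\pi p/q$ lies in $J$, $q\ge5$, and
\[
\omega=\omega_q+\sigma\eps,\qquad\sigma\in[-\sigma_0,\sigma_0],
\]
where $\sigma_0$ is a small constant independent of $q$. We regard $\Delta$ as a function of $\eps$, with $\sigma$ fixed. The first proposition is asymptotic and not uniform in $q$. The second supplies the uniformity.

\begin{proposition}\label{prop:leading}
For fixed $p/q$ and $\sigma$ we have $\Delta=O(\eps^{q-3})$ on the real band as $\eps\to0^+$. If $\sigma=0$, then
\[
\Delta(\theta,0)=\eps^{q-3}\operatorname{Re}\bigl(b_{p/q}e^{iq\theta}\bigr)+O(\eps^{q-2}),\qquad|b_{p/q}|\ge c^q|\Theta_{p/q}|,
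\]
where $c>0$ depends only on the family and on $J$.
\end{proposition}

\begin{proof}
Put $R=R_{\omega_q}$. Then $F=R\circ\exp Y$ with $Y\in\mathfrak g$ and $Y_1=V_0+\sigma\partial_\theta$. Normalize $Y_1,\dots,Y_{q-2}$ so that only weights divisible by $q$ remain. Since $\deg Y_j\le j+1$, the only surviving monomials of nonzero weight are $\zeta^{q-1}\partial_\eta$ and its conjugate, in $Y_{q-2}$. Thus a transformation $\id+O(\eps)$ brings $F$ to
\[
R\circ\exp\bigl(\eps Z+\eps^{q-2}P\bigr)+O(\eps^{q-1}),\qquad P=k\zeta^{q-1}\partial_\eta+\bar k\eta^{q-1}\partial_\zeta ,
\]
where $Z=V_0+\sigma\partial_\theta+O(\eps)$ is symmetric and divergence free. By (P1) and (P2), the splitting function in these coordinates is $\Delta[Z+\eps^{q-3}P]+O(\eps^{q-2})$.

The field $Z$ induces a Hamiltonian field in the variables $(\zeta\eta,w)$, with Hamiltonian $\zeta\eta(g+O(\eps))$. Both fixed points lie on the axis, so both graphs lie in the zero set of the second factor. Hence $\Delta[Z]=0$, and the first assertion follows from (P1) and (P3).

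Let $\sigma=0$. The coefficient of $\eps^{q-3}$ is the derivative of $\Delta[\cdot]$ at $V_0$ in the direction $P$. At the equator $H$ agrees with $g$ to first order, so this derivative is the Melnikov integral $\int_\R PH\,dt$ along the orbit
\[
w=\tanh t,\qquad\zeta=e^{i\theta}(\cosh t)^{-1-i\beta}.
\]
On the sphere $PH=-2|\zeta|^2\operatorname{Re}(k\zeta^q)$. Consequently
\[
b_{p/q}=-2k\int_\R(\cosh t)^{-2m}dt=-2k\sqrt\pi\,\frac{\Gamma(m)}{\Gamma(m+\frac12)},\qquad m=1+\frac{q(1+i\beta)}2 .
\]
Stirling's formula gives $|b_{p/q}|\ge cq^{-1/2}|k|$. By (P3), undoing the normalization does not alter this leading term.

It remains to identify $k$. In $\mathfrak g$, the terms of degree exactly $j+1$ at order $\eps^j$ transform independently of the others. So, in rescaled eigencoordinates, $f_{0,\omega_q}$ is conjugate by a map tangent to the identity to $R\circ\exp(Z'+P)+O(|X|^q)$. Here $Z'$ is symmetric and has no terms of degree less than two, so it vanishes on the $\zeta$ axis. The image of this axis solves \eqref{eq:param} with defect $\bar\lambda k\zeta^{q-1}\bar e+O(\zeta^q)$. The linear rescaling contributes a factor between $c^q$ and $C^q$, so $|k|\ge c^q|\Theta_{p/q}|$.
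\end{proof}

\begin{proposition}\label{prop:interp}
There are $c_0,C>0$, independent of $p/q$ and $\sigma$, with the following property. For $N\ge1$ put $r=c_0/(qN)$. There is a function $\widetilde\Delta(\theta,w;\eps)$, holomorphic in the full disc $|\eps|<r$ and bounded by $1$, such that on the real band
\[
|\Delta-\widetilde\Delta|\le C(\eps/r)^N\qquad(0<\eps<r).
\]
\end{proposition}

\begin{proof}
We follow the discrete averaging argument of \cite{GV}, keeping track of the dependence on complex $\eps$. Let $\Phi=F^q$. Since $R_{\omega_q}$ has order $q$ and commutes with $V_0$, we have on $\mathbb B_3$
\[
\Phi=\id+q\eps V,\qquad V=V_0+O(|\sigma|+q|\eps|).
\]
Moreover, for $qk|\eps|\le c$ the iterates $\Phi,\dots,\Phi^k$ are defined on $\mathbb B_3$ and lie within $1$ of the identity.

Let $\mathcal T$ be the operator of composition with $\Phi$. The map $(\mathcal T-1)^k\id$ is bounded by $2^k$ for $|\eps|\le c/(qk)$, and vanishes to order $k$ at $\eps=0$. By the Schwarz lemma it is bounded by $(2qk|\eps|/c)^k$. Therefore
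\[
Y=\frac1{q\eps}\sum_{k=1}^N\frac{(-1)^{k-1}}k(\mathcal T-1)^k\id
\]
is holomorphic for $|\eps|<r$ and satisfies $Y=V+O(q|\eps|)$, provided $c_0\le c/4$. For small $c_0$ and $\sigma_0$ we can define $\widetilde\Delta=\Delta[Y]$.

As a formal series in $\eps$, the operator $\log\mathcal T$ is a derivation. It agrees with the vector field $q\eps Y$ up to order $N$. Hence $(\exp(q\eps Y)-\Phi)/(q\eps)$ vanishes to order $N$ at $\eps=0$. It is bounded on $\mathbb B_2\times\{|\eps|<r\}$, so it is $O((|\eps|/r)^N)$. For real $\eps>0$, apply (P1) with $h=q\eps$, and then (P2).
\end{proof}

\subsection{Typical frequencies}

\begin{proof}[Proof of Theorem \ref{thm:main}(i)]
It suffices to consider $\omega\in\mathcal D_\gamma$ in a compact subinterval $J'$ of the interior of $J$.

\emph{The upper bound on $S$.} By (D1) there is $p/q$ with $q\approx\eps^{-1/2}$ and $|\omega-\omega_q|\le\sigma_0\eps$. Apply Proposition \ref{prop:interp} with $\sigma=(\omega-\omega_q)/\eps$ and $N=\lfloor c_0/(3q\eps)\rfloor\approx\eps^{-1/2}$. Then $\eps\le r/3$. By Proposition \ref{prop:leading}, $\widetilde\Delta$ vanishes at the origin to order at least $\min(N,q-3)$. The Schwarz lemma gives
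\[
S\le C\,3^{-\min(N,q-3)} .
\]
So $\log(1/S)\gtrsim\eps^{-1/2}$, for every small $\eps$.

\emph{A lower bound at a resonance.} Let $q$ be large, and take $\sigma=0$ and $N=\lceil M_1q\log q\rceil$, with $M_1$ to be chosen. For large $q$ we have $r\ge q^{-3}$. Choose a real $\theta_0$ with $\operatorname{Re}(b_{p/q}e^{iq\theta_0})=|b_{p/q}|$, and consider $z\mapsto\widetilde\Delta(\theta_0,0;rz)$ on the unit disc. As $N>q-3$, its Taylor coefficient of order $q-3$ is $|b_{p/q}|r^{q-3}$. By nondegeneracy and Cauchy's estimate, its maximum on $|z|=1/2$ is at least $q^{-(M+5)q}$.

Lemma \ref{lem:remez} gives $z\in[1/8,1/4]$ at which its modulus is at least $q^{-C_1q}$, with $C_1$ independent of $M_1$. Take $M_1=C_1+1$. Then the error $C4^{-N}$ in Proposition \ref{prop:interp} is negligible. We have found $\eps_q$, comparable to $1/(q^2\log q)$, such that
\begin{equation}\label{eq:seed}
|\Delta(\theta_0,0)|\ge\tfrac12q^{-C_1q}\qquad\text{at the parameter }(\eps_q,\omega_q).
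\end{equation}

\emph{Propagation.} Let $P=(\eps_0,\omega_0)$ be real, with $\eps_0>0$ small. For complex parameters nearby,
\[
F_{\eps,\omega}=R_{\omega_0}\circ(\id+\eps_0V),\qquad V=V_0+O\Bigl(\eps_0+\frac{|\eps-\eps_0|+|\omega-\omega_0|}{\eps_0}\Bigr).
\]
By Lemma \ref{lem:graph} and (P3), $\Delta(\theta_0,0)$ extends holomorphically to the bidisc of radius $c_1\eps_0$ about $P$, where it is bounded by $1$. Let $B_P$ be the real square with center $P$ and side $c_1\eps_0$, and put
\[
a(P)=1+\min_{B_P}\log\frac1{|\Delta(\theta_0,0)|}.
\]
If $|P'-P|\le c_1\eps_0/10$, then $B_{P'}$ contains the square with center $P$ and half the side of $B_P$. Lemma \ref{lem:remez}, rescaled, gives $a(P')\le Ca(P)$.

Now let $\omega_0\in\mathcal D_\gamma\cap J'$, and evaluate $\ell$ and $\approx$ at $\eps_0$. By (D1), choose $p/q$ with $q\approx\eps_0^{-1/2}$ and $|\omega_0-\omega_q|\le\eps_0$. Then $\eps_q\approx\eps_0$. We can go from $(\eps_q,\omega_q)$ to $(\eps_0,\omega_q)$ in $O(\log\ell)$ steps of the above size, and from there to $P$ in $O(1)$ steps. Starting from \eqref{eq:seed}, we obtain
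\[
a(P)\le C^{O(\log\ell)}\,q\log q\lesssim\eps_0^{-1/2}.
\]
Apply Lemma \ref{lem:remez} once more, with $t=e^{-\ell^2}$. It shows that $\log(1/S)\le C\ell^2a(P)\lesssim\eps_0^{-1/2}$ on $B_P$, outside a subset of relative measure $e^{-\ell^2}$.

\emph{The exceptional set.} Cover $[2^{-j-1},2^{-j}]\times(\mathcal D_\gamma\cap J')$ by $O(2^j)$ squares $B_P$ centered in this set. The union of their exceptional subsets has measure $O(e^{-cj^2})$. By the Chebyshev inequality and the Borel--Cantelli lemma, for almost every $\omega$ its slice at $\omega$ has length at most $e^{-cj^2/2}$ for all large $j$. We take $\mathcal E$ to be the union of these slices.
\end{proof}

\section{Heteroclinic sets and chaos}\label{sec:chaos}

Throughout this section $\omega\in\mathcal D_\gamma$ is fixed, $\eps$ is small, and
\[
A:=\log(1/S)\approx\eps^{-1/2}.
\]
We show that this implies parts (ii) and (iii) of Theorem \ref{thm:main}.

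\subsection{The pattern of lobes}

Let $\Omega_\pm$ be the real regions $\{|\zeta|^2+w^2\le1.21,\ \pm w\ge-1/2\}$. On $\Omega_+$ we have $|u_1|<3$, so
\[
g_2=g-(1+w)^{-2}\psi(u)
\]
is defined near $\Omega_+$. Its zero set is the local stable manifold of $p_2$. Define $g_1$ near $\Omega_-$ in the same way from the unstable manifold of $p_1$. We claim that
\begin{equation}\label{eq:gi}
g_i=g+O(\eps),\qquad g_i\circ F=\bigl(1+2\eps w+O(\eps^2)\bigr)g_i ,
\end{equation}
where the errors are bounded in the $C^2$ norm.

The first estimate follows from Lemma \ref{lem:graph}. By \eqref{eq:F}, (P1) and (P2), the function $g_i-g$ is within $O(\eps^2)$ of a rotation invariant function of size $O(\eps)$. So composition with $F$ changes it by $O(\eps^2)$. Hence $g_i\circ F-(1+2\eps w)g_i=O(\eps^2)$ on a complex neighborhood. This function vanishes where $g_i=0$, and division by $g_i$ gives the second estimate.

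Near the band we also have $g_2=(1+O(\eps))(g-\gamma^s)$ and $g_1=(1+O(\eps))(g-\gamma^u)$.

\begin{lemma}\label{lem:periodic}
There is a point with $|w|\le\eps$ at which $|\Delta|\ge cS$. For $|w|\le1/4$,
\begin{equation}\label{eq:bernstein}
|D\Delta|\le CAS,\qquad|D^2\Delta|\le CA^2S .
\end{equation}
If $n$ is an integer and $|w|,|n|\eps\le10\eps^{0.4}$, then
\begin{equation}\label{eq:periodic}
\Delta(\theta+n\omega,w+n\eps)=\Delta(\theta,w)+O(\eps^{1/4}S).
\end{equation}
\end{lemma}

\begin{proof}
On $W^u(p_1)$ the map acts by
\[
(\theta,w)\mapsto\bigl(\theta+\omega-\eps\beta w,\ w+\eps(1-w^2)\bigr)+O(\eps^2).
\]
By \eqref{eq:gi}, each step multiplies $\Delta$ by $1+O(\eps)$. Every point of the band reaches $|w|\le\eps$ in $O(1/\eps)$ forward or backward steps. This proves the first claim.

Restrict $\Delta$ to a complex line with a real direction through a real point with $|w|\le1/4$. It is bounded by $1$ on a disc of fixed radius, and by $S$ on the real diameter. The two constants theorem gives $|\Delta|\le S^{1-C/A}\le C'S$ on the disc of radius $1/A$. Cauchy's estimate yields \eqref{eq:bernstein}.

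In the range of \eqref{eq:periodic}, $n$ steps move $(\theta,w)$ to $(\theta+n\omega,w+n\eps)+O(\eps^{0.8})$ and multiply $\Delta$ by $1+O(\eps^{0.4})$. Now use \eqref{eq:bernstein}.
\end{proof}

\begin{lemma}\label{lem:signs}
There are $\nu\approx1$, with $\nu\le1$, and $W_2\approx\eps^{1/2}$ such that $\Delta$ takes a value $\ge7\nu S$ and a value $\le-7\nu S$
\begin{enumerate}
\item[(a)] on every arc of the equator of length $W_2$;
\item[(b)] on every segment $\theta=\mathrm{const}$ of length $W_2$ contained in $|w|\le2\eps^{0.4}$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma \ref{lem:periodic}, $|\Delta|\ge cS$ on a square $|\theta-\theta_0|,|w|\le W$, where $W\approx\eps^{1/2}$. By (D2), choose $n_1\approx\eps^{-1/2}$ such that $n_1\eps\le W/2$ and the points $n\omega$, $0\le n\le n_1$, are $2W$-separated. By \eqref{eq:periodic}, $|\Delta|\ge cS/2$ on the disjoint rectangles $|\theta-\theta_0-n\omega|<W$, $|w|\le W/2$. Hence
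\begin{equation}\label{eq:L1}
\int_{|w|\le W/2}|\Delta|\,d\theta\,dw\gtrsim SW .
\end{equation}

Next we use the preservation of volume. Let $\chi(w)$ be $0$ for $w\le-W$, be $1$ for $w\ge W$, and be affine in between. Let $\mathbf 1_i$ be the indicator function of $\{g_i>0\}$. The function $G=\chi\mathbf 1_2+(1-\chi)\mathbf 1_1$, extended by zero, has compact support. By \eqref{eq:gi},
\[
G\circ F-G=(\chi\circ F-\chi)(\mathbf 1_2-\mathbf 1_1),
\]
and the left side has integral zero. The factor $\mathbf 1_2-\mathbf 1_1$ equals the sign of $\Delta$ between the two graphs and vanishes elsewhere. Between the graphs $F$ increases $w$ by $\eps(1+o(1))$. The volume element is $\frac12\,d\theta\,dw\,dg$. Integrating in $g$, we obtain
\[
\int\kappa\,\Delta\,d\theta\,dw=0
\]
for a weight $0\le\kappa\le1$ which is at least $1/4$ on $|w|\le W/2$ and vanishes for $|w|\ge2W$. Together with \eqref{eq:L1}, this shows that $\Delta\gtrsim S$ at one point of $|w|\le2W$ and $-\Delta\gtrsim S$ at another.

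Move these points to $|w|\le\eps$ by \eqref{eq:periodic}, and apply \eqref{eq:bernstein}. We find $\nu\approx1$, $W_1\approx\eps^{1/2}$ and $\theta_\pm$ such that $\pm\Delta\ge8\nu S$ on the square $|\theta-\theta_\pm|,|w|\le W_1$. Then $\pm\Delta\ge7\nu S$ on its translates by $(n\omega,n\eps)$, for $|n|\eps\le10\eps^{0.4}$.

The translates with $0\le n\le W_1/\eps$ meet the equator, and (D2) gives (a). For (b), take $W_2\approx\eps^{1/2}$ so large that any $\lfloor W_2/\eps\rfloor$ consecutive multiples of $\omega$ are $W_1$-dense. Then each segment meets a translate of each square.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(ii)]
Lemma \ref{lem:signs}(a) gives $\mathcal N\gtrsim\eps^{-1/2}$. The periodic function $\Delta(\cdot,0)$ is holomorphic and bounded by $1$ in a fixed strip, and it is at least $\nu S$ at a real point. Jensen's inequality gives $\mathcal N\le C\log(1/(\nu S))\lesssim\eps^{-1/2}$.
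\end{proof}

\subsection{Passage through the bubble}

An orbit just inside the wall travels to $p_2$, down the axis to $p_1$, and up the wall again. To follow it we need an axis which is invariant up to an error much smaller than $S$.

\begin{lemma}\label{lem:axis}
There is an analytic curve $\zeta=\phi(w)$, $|w|\le3/2$, with $\phi=O(\eps^2)$ in $C^3$, such that the function $\xi=\zeta-\phi(w)$ satisfies $\xi\circ F=O(e^{-c/\eps})$ in $C^1$ along the curve.
\end{lemma}

The proof is in the appendix. The function $\xi\circ F-\lambda(1-\eps(1+i\beta)w)\xi$ is $O(\eps^2)$ in $C^3$, and is exponentially small along $\xi=0$. Hence
\begin{equation}\label{eq:xi}
\xi\circ F=\lambda\bigl(1-\eps(1+i\beta)w\bigr)\xi+\eps^2(a_1\xi+a_2\bar\xi)+O(e^{-c/\eps}),
\end{equation}
where $a_1,a_2$ are bounded in $C^1$ and the last term is estimated in $C^1$.

Put $r=|\xi|^2$, $g_+=g_2$ and $g_-=g_1$. On the regions
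\[
\mathcal R_\pm=\{X\in\Omega_\pm:\ e^{-2A}\le rg_\pm\le\eps\}
\]
define an energy, a time and an angle by
\begin{gather*}
L_\pm=\log(rg_\pm),\qquad t_\pm=\mp\tfrac12\log r\pm(2|\zeta|^2-1+w^2)\,b(\pm w),\qquad\vartheta=\arg\xi-\tfrac\beta2\log r,\\
\text{where}\qquad b(w)=\frac{\log((1+w)/2)}{1-w^2}.
\end{gather*}
The function $b$ is analytic for $w>-1$. We write $\Lambda_\pm=(L_\pm,t_\pm,\vartheta)$, and measure tangent vectors by
\[
\|v\|=|v|+|d\xi(v)/\xi|+|dg_\pm(v)/g_\pm| .
\]
We call a function \emph{$O_1(\delta)$} if it is $O(\delta)$ and its differential is $O(\delta)\|v\|$.

\begin{lemma}\label{lem:coords}
On $\mathcal R_\pm$ we have
\[
\Lambda_\pm\circ F=\Lambda_\pm+(0,\eps,\omega)+O_1(\eps^2),\qquad\|v\|\le C|d\Lambda_\pm(v)| .
\]
\end{lemma}

\begin{proof}
On $\mathcal R_\pm$ we have $|\xi|\ge e^{-A}/2$, and $A\ll1/\eps$. So the last term of \eqref{eq:xi} is negligible, and \eqref{eq:gi} and \eqref{eq:xi} give
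\[
\log\xi\circ F-\log\xi=i\omega-\eps(1+i\beta)w+O_1(\eps^2),\qquad
\log g_\pm\circ F-\log g_\pm=2\eps w+O_1(\eps^2).
\]
This proves the claim for $L_\pm$ and $\vartheta$. By the reflection $w\mapsto-w$, it is enough to prove the rest for the sign $+$.

Put $\rho=|\zeta|^2$ and $\Psi(\rho,w)=(2\rho-1+w^2)b(w)$. Along $V_0$ we have $\Psi=\dot w\,b$, $\ddot w=2w(w^2-1)$ and $\dot w^2=(1-w^2)^2-4\rho g$. Therefore
\begin{equation}\label{eq:time}
V_0\bigl(-\tfrac12\log\rho+\Psi\bigr)=w+(1-w^2)\bigl((1-w^2)b\bigr)'-4\rho g\,b'=1-4\rho g\,b' .
\end{equation}
The function $\Psi$ is smooth and rotation invariant, and $\rho g=rg_++O_1(\eps)=O_1(\eps)$. Hence $t_+\circ F-t_+=\eps+O_1(\eps^2)$.

For the norm, let $v_1=d\log r(v)$ and $v_2=dw(v)$. Differentiating $g_+=1-w^2-r+O(\eps)$ and the definition of $t_+$ gives
\begin{align*}
(g-\rho)v_1-2wv_2&=g_+\,dL_+(v)+O(\eps)\|v\|,\\
(\rho\Psi_\rho-\tfrac12)v_1+\Psi_wv_2&=dt_+(v)+O(\eps)\|v\|.
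\end{align*}
The coefficients are bounded. The determinant is the negative of \eqref{eq:time}, so it is $-1+O(\eps)$. Thus $|v_1|+|v_2|\le C|d\Lambda_+(v)|+O(\eps)\|v\|$. Finally $d\log g_+=dL_+-d\log r$ and $d\arg\xi=d\vartheta+\frac\beta2d\log r$, which bounds the remaining terms in $\|v\|$.
\end{proof}

For $|w|\le1/2$ we have $r+g_\pm=1-w^2+O(\eps)$. So this portion of $\mathcal R_\pm$ consists of an \emph{outer part}, where $g_\pm=O(\eps)$, and an \emph{inner part}, where $r=O(\eps)$. Substitution gives the following formulas, all up to $O_1(\eps)$. On the outer part,
\begin{equation}\label{eq:outer}
\begin{gathered}
L_+=\log\bigl((1-w^2)(g-\gamma^s)\bigr),\qquad L_-=\log\bigl((1-w^2)(g-\gamma^u)\bigr),\\
t_\pm=\artanh w\mp\log2,\qquad\vartheta=\theta-\tfrac\beta2\log(1-w^2).
\end{gathered}
\end{equation}
On the inner part,
\begin{equation}\label{eq:inner}
L_-=L_+,\qquad t_\pm=\mp\tfrac12L_\pm-\artanh w\pm\log2,\qquad t_-=t_++L_+-\log4 .
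\end{equation}
The last identity is the source of the stretching: it turns a difference in energy into a difference in time.

\begin{definition}
Let $k=(g-\gamma^s)/S$ be the scaled height above the stable manifold. A compact $C^1$ arc in $|w|\le\eps^{0.3}$ is \emph{admissible} if $\nu\le k\le4\nu$ on it, if it is parameterized by $\log k$ over an interval of length $\eps^{0.4}$, and if
$|d\theta|+|dw|\le\eps^{0.3}|d\log k|$ along it.
\end{definition}

Admissible arcs exist, for instance on the line $\theta=w=0$.

\begin{lemma}\label{lem:passage}
For each admissible arc there is $1\le N\le CA/\eps$ such that its first $N$ iterates lie in $\Omega_+\cup\Omega_-$ and its $N$-th iterate has the following form. It is a $C^1$ graph over an interval of $w$ of length at least $\eps^{0.4}/2$, contained in $|w|\le2\eps^{0.4}$. Along it
\[
\frac{d\theta}{dw}=O(\eps^{0.3}),\qquad\frac{g-\gamma^u}S=k_*+O(\eps^{0.4}),\qquad\frac d{dw}\,\frac{g-\gamma^u}S=O(1),
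\]
for a constant $k_*\in[\nu,4\nu]$.
\end{lemma}

\begin{proof}
The arc starts in the outer part of $\mathcal R_+$, with $L_+=-A+O(\log\ell)$ and $t_+=-\log2+o(1)$. By Lemma \ref{lem:coords}, over $O(A/\eps)$ steps in $\mathcal R_\pm$ the energy drifts by $O(\eps A)$, and the vector $d\Lambda_\pm(v)$ changes by a relative amount $O(\eps A)$. Note that $\eps A=o(\eps^{0.4})$. In particular the bounds on $rg_\pm$ persist, and $(L_\pm,t_\pm)$ stays constant along the arc up to $o(1)$. Since $g_\pm>0$, an orbit can leave $\mathcal R_\pm$ only through $w=\mp1/2$.

The time $t_+$ increases by $\eps+O(\eps^2)$ at each step, and $t_+\le-\frac12L_++C$ on $\mathcal R_+$. So an orbit leaves $\mathcal R_+$ within $CA/\eps$ steps. By \eqref{eq:outer} it cannot do so through the outer part, where $t_+$ would be below its initial value. Stop at the first time when some point of the arc lies in the inner part with $w\le0$. By \eqref{eq:inner} and connectedness, the whole arc then lies in the inner part, with $w=o(1)$.

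We now switch to $\Lambda_-$, and $t_-$ increases from $\frac12L_-+O(1)$. By \eqref{eq:inner}, the arc cannot leave $\mathcal R_-$ through the inner part. By \eqref{eq:outer}, it cannot leave through the outer part while $t_-\le\log2+\frac12$. Let $N$ be the first time when $t_-\ge\log2$ on the whole arc. Then $N\le CA/\eps$. Since $t_-=\frac12\log r+O(1)$, the arc is now near the sphere and away from the poles. There $t_-=\artanh w+\log2+O(\eps)$, so the arc lies in the outer part and has a point with $w=O(\eps)$.

Let $v$ be the tangent vector in the parameter $\log k$. Initially $d\Lambda_+(v)=(1,0,0)+O(\eps^{0.3})$, by \eqref{eq:outer}. This persists until the switch. By \eqref{eq:inner} it then becomes $d\Lambda_-(v)=(1,1,0)+O(\eps^{0.3})$, which persists until time $N$. By \eqref{eq:outer}, at time $N$ we have
\[
dw(v)=1+o(1),\qquad d\theta(v)=O(\eps^{0.3}),\qquad d\log(g-\gamma^u)(v)=O(1).
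\]
The energy has changed by $O(\eps^{0.4})$, so $g-\gamma^u$ equals the initial value of $g-\gamma^s$ up to a factor $1+O(\eps^{0.4})$. All the claims follow.
\end{proof}

\subsection{Topological entropy}

\begin{proof}[Proof of Theorem \ref{thm:main}(iii)]
We first show that the image arc in Lemma \ref{lem:passage} contains two admissible arcs at mutual distance at least $\eps^{0.4}/10$. Along the image, $\theta=\theta_1+O(\eps^{0.7})$ for a constant $\theta_1$, and $k=(g-\gamma^u)/S+\Delta/S$. Put
\[
\tilde k(w)=k_*+\Delta(\theta_1,w)/S .
\]
By \eqref{eq:bernstein} and Lemma \ref{lem:passage},
\begin{equation}\label{eq:k}
k=\tilde k+O(\eps^{0.1}),\qquad\frac{dk}{dw}=\tilde k'+O(\eps^{-0.35}),\qquad|\tilde k'|\lesssim\eps^{-1/2},\qquad|\tilde k''|\lesssim\eps^{-1}.
\end{equation}

By Lemma \ref{lem:signs}(b), on any interval of length $W_2$ the function $\tilde k$ takes a negative value and a value at least $8\nu$. So it crosses $[2\nu,3\nu]$. The mean value theorem gives a point $w_*$ of that interval with
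\[
2\nu\le\tilde k(w_*)\le3\nu,\qquad|\tilde k'(w_*)|\ge\nu/W_2\approx\eps^{-1/2}.
\]
By \eqref{eq:k}, for $|w-w_*|\le\eps^{0.6}$ we have $\nu\le k\le4\nu$ and $|d\log k/dw|\gtrsim\eps^{-1/2}$. On this interval $\log k$ is monotone, and its variation is $\gtrsim\eps^{0.1}$. So this piece contains an admissible arc. Doing this in the middle of the first third and of the last third of the image gives the two arcs.

Start from one admissible arc and repeat the construction. Each infinite binary sequence determines nested compact subarcs, and so a point whose forward orbit stays in $\Omega_+\cup\Omega_-$. Let $N_*=CA/\eps$ be the bound in Lemma \ref{lem:passage}. If two sequences differ within their first $j$ symbols, the two orbits are $\eps^{0.4}/10$ apart at some time not exceeding $jN_*$.

Let $\mathcal K$ be the compact set of points whose forward orbits stay in $\Omega_+\cup\Omega_-$. The entropy of $F$ on $\mathcal K$ is at least $(\log2)/N_*\gtrsim\eps^{3/2}$. It equals the entropy on the compact invariant set $\bigcap_{n\ge0}F^n(\mathcal K)$. Undoing the scaling completes the proof.
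\end{proof}

\section{Application to the Lomel\'{\i} map}\label{sec:lomeli}

It remains to bound the resonant coefficients from below. We do this by finding a complex parameter at which a derivative of $\Theta_{p/q}$ is an explicit product.

For the map \eqref{eq:lomeli}, the solution of \eqref{eq:param} has the form $K(\zeta)=(y(\lambda\zeta),y(\zeta),y(\bar\lambda\zeta))$, with $y=\zeta+\sum_{j\ge2}y_j\zeta^j$. Let $E_j$ be the coefficient of $\zeta^j$ in $Q(y(\lambda\zeta),y(\zeta))$, and let $\Pi(t)=(t-1)(t-\lambda)(t-\bar\lambda)$. The homological equations are
\begin{equation}\label{eq:homological}
\Pi(\lambda^j)\,y_j=\lambda^jE_j\qquad(2\le j\le q-2).
\end{equation}
They make sense for any complex quadratic form $Q$, and $E_j$ is a homogeneous polynomial of degree $j-1$ in its coefficients. The $\bar e$ component of $(1,0,0)$ is $\bar\lambda/\Pi'(\bar\lambda)$, so
\begin{equation}\label{eq:ThetaE}
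\Theta_{p/q}=\bar\lambda E_{q-1}/\Pi'(\bar\lambda),\qquad|\Theta_{p/q}|\ge|E_{q-1}|/4 .
\end{equation}
With $d=a-c$ and $s=(a+c)/2$, the normalized forms are
\[
Q=xy+\tfrac d2(x^2-y^2)+s(x-y)^2 .
\]

\begin{lemma}\label{lem:product}
Fix $d\in\R$ and $\omega=2\pi p/q\in(0,\pi)$, with $q\ge5$. At the complex parameter $s_*=(1+id\sin\omega)/(2-2\cos\omega)$ we have
\[
\Bigl|\frac{\partial E_{q-1}}{\partial s}\Bigr|\ge(2-2\cos\omega)\Bigl(\frac{\cot(\omega/2)}4\Bigr)^{q-3}.
\]
\end{lemma}

\begin{proof}
At $s_*$ we have $Q(\lambda,1)=0$, so $Q=(x-\lambda y)\,m(x,y)$ for a linear form $m$. A computation gives
\[
m(\lambda,1)=\partial_xQ(\lambda,1)=-d+i\cot(\omega/2).
\]
Since $E_2=Q(\lambda,1)=0$, induction in \eqref{eq:homological} gives $y_j=0$ for $2\le j\le q-2$.

Denote $\partial_s$ at $s_*$ by a prime. Then $E_2'=(\lambda-1)^2$. For $j\ge2$, the only terms of $E_{j+1}$ with nonzero derivative are those containing $y_1y_j$, where $y_1=1$. Thus
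\[
E_{j+1}'=(\lambda^j-\lambda)\,m(\lambda,1)\,y_j'=\frac{\lambda^j\,m(\lambda,1)}{(\lambda^j-1)(\lambda^j-\bar\lambda)}\,E_j'\qquad(2\le j\le q-2).
\]
Each of these $q-3$ factors has modulus at least $\cot(\omega/2)/4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
(a) Fix a compact interval $J\subset(0,\pi)$ and a compact interval $B$ of values of $s$. Choose a closed disc $K$ centered at zero which contains $B$ and the unit discs about all the points $s_*$, for $\omega\in J$. Let $U$ be the open disc of twice the radius.

For $2\pi p/q\in J$, the coefficient $\Theta_{p/q}$ is a polynomial in $s$ of degree less than $q$. Lemma \ref{lem:product}, \eqref{eq:ThetaE} and Cauchy's estimate give $\max_K|\Theta_{p/q}|\ge c^q$. Bernstein's inequality gives $\sup_U|\Theta_{p/q}|\le2^q\max_K|\Theta_{p/q}|$. Apply Lemma \ref{lem:remez} to $\Theta_{p/q}/\sup_U|\Theta_{p/q}|$, with $A=q$ and $t=q^{-3}$. We obtain $M$ such that
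\[
\Leb\{s\in B:\ |\Theta_{p/q}|<q^{-Mq}\}\le q^{-3}\Leb B .
\]
The sum over all $p<q$ converges. The Borel--Cantelli lemma, applied to countably many $J$ and $B$, proves (a).

(b) In any family, $\Theta_{p/q}$ is a polynomial in the nonlinear Taylor coefficients of $f_{0,\omega}$. Give the coefficients of degree $j$ the grade $j-1$. Rescaling the phase space shows that this polynomial is homogeneous of grade $q-2$.

The Taylor coefficients of $\Sigma_Q\circ f_{0,\omega}$ are affine functions of $Q$. The linear part does not depend on $Q$, and the quadratic part is that of $f_{0,\omega}$ plus $(Q(x,y),0,0)$. So $\Theta_{p/q}$ is a polynomial in $Q$ of degree at most $q-2$. Only the quadratic coefficients contribute to its part of degree $q-2$, and this part is therefore \eqref{eq:ThetaE}.

The maximum of a polynomial on a ball centered at zero is at least that of any of its homogeneous parts. By Lemma \ref{lem:product} with $d=0$, we get $\max_K|\Theta_{p/q}|\ge c^q$ on a fixed ball $K\subset\C^3$, for $2\pi p/q$ in a compact subinterval of $I$. The argument in (a) now applies, with $B$ a cube in $\R^3$.
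\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:axis}]
Write $Z=(\zeta,\eta)$ and
\[
F(Z,w)=\bigl(RZ+\eps P(Z,w),\ w+\eps P_3(Z,w)\bigr),\qquad R=\operatorname{diag}(\lambda,\bar\lambda).
\]
The functions $P$ and $P_3$ are holomorphic and bounded, and $P(0,w)=O(\eps)$ by \eqref{eq:F}. Starting with $\phi_0=0$, define curves $Z=\phi_j(w)$ by
\[
(1-R)\phi_{j+1}=\eps P(\phi_j,w)+\phi_j(w)-\phi_j\bigl(w+\eps P_3(\phi_j,w)\bigr).
\]
The invariance defect of $\phi_j$ is then
\[
R\phi_j+\eps P(\phi_j,w)-\phi_j\bigl(w+\eps P_3(\phi_j,w)\bigr)=(1-R)(\phi_{j+1}-\phi_j).
\]

Fix a large constant $M\ge2\sup|P_3|$. Let $\delta_j$ be the supremum of $|\phi_j-\phi_{j-1}|$ on the disc $|w|\le3-jM\eps$. Then $\delta_1=O(\eps^2)$. Suppose that $\delta_{i+1}\le\delta_i/2$ for $i<j$. Then $\phi_j$ and $\phi_{j-1}$ are bounded by $2\delta_1$. On the disc whose radius is smaller by $M\eps/2$, Cauchy's estimate shows that their derivatives are $O(\eps)$, and that $|\phi_j'-\phi_{j-1}'|\le2\delta_j/(M\eps)$. Subtracting two consecutive instances of the recursion gives
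\[
\delta_{j+1}\le C(\eps+1/M)\,\delta_j\le\delta_j/2,
\]
since $C$ does not depend on $M$.

Stop at $j=\lfloor1/(M\eps)\rfloor-1$. On $|w|\le2$ the curve $\phi_j$ is $O(\eps^2)$, and its defect is $O(2^{-j})$. The recursion preserves real curves. We take $\phi$ to be the first component of $\phi_j$. Cauchy's estimate gives the bounds on the derivatives.
\end{proof}

\end{document}
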